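\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\T{{\mathcal T}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\Var{\operatorname{Var}}

\title{Exponential functionals of infinitely many Brownian motions and a characterisation of the KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study infinite families of Brownian curves weighted by exponential functionals of the gaps between neighbours. With finitely many curves, this weighting produces the diffusions associated with class-one Whittaker functions. With infinitely many, it is the Gibbs property of the KPZ line ensemble. We prove that any such family whose top curve becomes stationary when a parabola is added is the KPZ line ensemble, up to an independent additive constant, and that this ensemble is extremal. This is the positive-temperature form of a conjecture of Sheffield, Corwin and Hammond. The proof uses no exact formulas and applies to any finite positive combination of increasing exponentials. We then obtain the KPZ line ensemble as a limit of ground states of the quantum Toda chain in a constant field. It follows that its deep curves are rigid and that the spatial covariance of the narrow wedge solution of the KPZ equation is completely monotone.
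\end{abstract}

\section{Introduction}

Take a real Brownian motion $B$ with drift $\mu>0$ and weight its law by $\exp(-\frac12\int_0^\infty e^{-2B_s}ds)$. The result is the diffusion with generator
\[
\frac12\frac{d^2}{dx^2}+\Big(\frac{d}{dx}\log K_\mu(e^{-x})\Big)\frac{d}{dx},
\]
which was found by Matsumoto and Yor~\cite{my}. Baudoin and O'Connell~\cite{bo} applied the same operation to a Brownian motion in $\R^n$ and an arbitrary finite family of exponential functionals, and described the diffusions that arise. For the functionals $\int e^{B^{k+1}-B^k}$ one obtains the generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$, where $\psi$ is a class-one Whittaker function. O'Connell~\cite{oc} showed that this process governs the partition functions of a directed polymer.

All of the latter diffusions, whatever their drift or starting point, have the same local description. Given their values at the two ends of an interval $I$, the coordinates $L_1,L_2,\ldots$ are independent Brownian bridges weighted by
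\begin{equation}\label{weight}
\exp\Big(-\sum_k\int_I e^{L_{k+1}(x)-L_k(x)}\,dx\Big).
\end{equation}
This description still makes sense for infinitely many curves, and is then called the $\mathbf H$-Brownian Gibbs property. Letting $n\to\infty$ in O'Connell's process, Corwin and Hammond~\cite{ch2} constructed, for each $t>0$, a family with this property, the \emph{KPZ line ensemble}. Its top curve is $\log Z(t,\cdot)$, where $Z$ solves the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ with $Z(0,\cdot)=\delta_0$ and $\xi$ is space-time white noise. The other curves were identified by Nica~\cite{nica} in terms of the multi-layer equation of O'Connell and Warren~\cite{ow}. The process $\log Z(t,x)+x^2/2t$ is stationary in $x$.

It is natural to ask whether the weight (\ref{weight}) and this one symmetry already determine the ensemble. At zero temperature, where (\ref{weight}) is replaced by the condition that the curves do not meet, Corwin and Hammond~\cite[Conjecture 3.2]{ch1} recorded Sheffield's conjecture that the extremal stationary ensembles are the vertical shifts of the Airy line ensemble. This was proved by Aggarwal and Huang~\cite{ah}, as a consequence of a stronger theorem in which the top curve need only be parabolic to leading order. Their argument rests on a detailed analysis of non-intersecting Brownian bridges and their limit shapes. At positive temperature, Dimitrov~\cite{dim} showed that an ensemble is determined by the law of its top curve. This leaves open which laws can occur, and we know of no earlier classification.

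We prove that if $L$ has the Gibbs property (\ref{weight}) and $L_1(x)+x^2/2t$ is stationary, then $L$ is the KPZ line ensemble plus an independent random constant. We assume nothing about moments, extremality or the lower curves. The same uniqueness holds when $e^g$ is replaced by a positive combination of increasing exponentials, such as the Morse interaction in the examples of~\cite{bo}, for which no exact solution is known in higher rank.

The idea is to sample two ensembles independently and look at the sign of their difference. We use Sheffield's cluster swapping~\cite{sh}, according to which only the sign clusters attached to the boundary carry any information. If negative clusters reach the top curve with positive density, they cut the half-plane into narrow corridors. Inside a corridor, a coupling of the type used by Funaki and Spohn~\cite{fs} shows that an asymmetry between the two ensembles at the top must be amplified faster than any power of the depth, much as in the Phragm\'en--Lindel\"of principle. On the other hand, the force between the $k$th and $(k+1)$st curves is positive and has mean at most $k/t$. These facts are incompatible unless the two top curves are stochastically ordered, and uniqueness follows.

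The paper is arranged as follows. Section 2 states the main theorem and collects some consequences of the Cameron--Martin formula. In section 3 we compare two ensembles and prove uniqueness. In section 4 we construct the ensemble from ground states of the Toda chain in a constant field, and estimate the fluctuations of its deep curves. The last section specialises these results to the KPZ equation.

\section{Gibbs ensembles and their exponential functionals}

In this section we fix the setting and state the main theorem. We also prove the two facts about a single ensemble that will be needed.

\subsection{Definitions and main result}

Throughout, $t>0$ is fixed and
\[
H(g)=e^g+\sum_{j=1}^d c_je^{\alpha_jg},\qquad d\ge0,\quad c_j>0,\quad 0<\alpha_j<1 .
\]
Any finite positive combination of increasing exponentials can be put in this form by Brownian scaling and a shift of the $k$th curve by a multiple of $k$. The case $d=0$ is (\ref{weight}). With $\alpha=\min(1,\alpha_1,\ldots,\alpha_d)$ we have
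\begin{equation}\label{H}
\alpha H\le H'\le H,\qquad \alpha H'\le H''\le H' .
\end{equation}

An \emph{ensemble} is a random element $L=(L_k(x),\ k\ge1,\ x\in\R)$ of $C(\N\times\R)$, with the topology of locally uniform convergence. Its gaps are $g_k=L_{k+1}-L_k$. For $n\ge1$ and a compact interval $I$, let $\F_{n,I}$ be generated by the $L_k(x)$ for which $k>n$ or $x$ is not interior to $I$. We call $L$ a \emph{Gibbs ensemble} if, for all $n$ and $I$, the conditional law of $(L_1,\ldots,L_n)$ on $I$ given $\F_{n,I}$ is that of independent standard Brownian bridges with the prescribed endpoints, weighted by
\[
\exp\Big(-\sum_{k=1}^n\int_IH(g_k(x))\,dx\Big)
\]
and normalised. The tail $\sigma$-field is $\T=\bigcap_n\F_{n,[-n,n]}$, and $L$ is \emph{extremal} if $\T$ is trivial. Conditioning on tail events preserves the Gibbs property; see~\cite[Chapter 7]{geo}.

Set $h_k(x)=L_k(x)+x^2/2t$. Translating $h$ by $s$ corresponds to the map
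\[
(\theta_sL)_k(x)=L_k(x+s)+sx/t+s^2/2t .
\]
It preserves the Gibbs property, since the same affine function is added to every curve. We say that $L$ is \emph{stationary}, or \emph{ergodic}, if its law is invariant, or invariant and ergodic, under the flow $(\theta_s)$.

\begin{thm}\label{main}
There is a stationary, extremal Gibbs ensemble $\Lambda$ with the following property. If $L$ is a Gibbs ensemble such that $x\mapsto L_1(x)+x^2/2t$ is a stationary process, then $L$ has the same law as $\Lambda+c$, where $c$ is a real random variable independent of $\Lambda$.
\end{thm}

The proof is completed in section 4. For $H(g)=e^g$, we show in section 5 that $\Lambda$ can be taken to be the KPZ line ensemble.

\subsection{Shifting the first $k$ curves}

Let $f$ be continuous and piecewise linear with compact support. For $y=(y_1,\ldots,y_k)$, write $y+f=(y_1+f,\ldots,y_k+f)$ and
\[
M_f(y)=\exp\Big(\sum_{j=1}^k\int f'\,dy_j-\frac k2\int f'^2dx\Big).
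\]
Subtracting $f$ from the first $k$ curves replaces $g_k$ by $g_k+f$ and leaves the other gaps unchanged. The Gibbs property and the Cameron--Martin formula therefore give, for every measurable $\Phi\ge0$ and with $y=(L_1,\ldots,L_k)$,
\begin{equation}\label{cm}
\E\Big[\Phi(y)\exp\Big(-\int\big(H(g_k+f)-H(g_k)\big)dx\Big)\Big]=\E\,\frac{\Phi(y+f)}{M_f(y+f)} .
\end{equation}

The next lemma is Dimitrov's theorem~\cite{dim}. We include a short proof for our class of interactions.

\begin{lem}\label{top}
The law of a Gibbs ensemble is determined by the law of its top curve. In particular, if $h_1$ is a stationary process, then $L$ is stationary.
\end{lem}

\begin{proof}
Suppose that the law of $y=(L_1,\ldots,L_k)$ is known, and let $\psi\ge0$ be continuous with compact support. Choose functions $f_m\ge0$ as above, consisting of thin spikes inside a fixed compact set, such that the Lebesgue measure of the support of $f_m$ tends to zero and $(e^{f_m}-1)dx\to\psi\,dx$ weakly. By H\"older's inequality, $\int(e^{\alpha_jf_m}-1)dx\to0$ for each $j$. Hence $\int(H(g_k+f_m)-H(g_k))dx\to\int\psi e^{g_k}dx$.

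By (\ref{cm}) and dominated convergence, $\E[\Phi(y)\exp(-\int\psi e^{g_k}dx)]$ is known for every bounded $\Phi\geq0$. These Laplace functionals determine the joint law of $y$ and $g_k$, and the first claim follows by induction. For the second, compare $L$ with $\theta_sL$.
\end{proof}

\begin{lem}\label{force}
If $L$ is an ergodic Gibbs ensemble, then $\E H'(g_k(0))\le k/t$. Consequently $\E H(g_k(0))\le k/(\alpha t)$.
\end{lem}

\begin{proof}
Take $\Phi=M_f$ and $f=-\varepsilon T_R$ in (\ref{cm}), where $T_R(x)=(1-|x|/R)^+$. We obtain $\E e^{\Xi}=1$, where
\[
\Xi=\int\big(H(g_k)-H(g_k-\varepsilon T_R)\big)dx-\frac{\varepsilon kR}{t}-\frac{\varepsilon}{R}\sum_{j=1}^k\big(2h_j(0)-h_j(R)-h_j(-R)\big)-\frac{\varepsilon^2k}{R}.
\]
Thus $\P(\Xi>\sqrt R)\to0$ as $R\to\infty$. By stationarity, the last two terms tend to zero in probability. The integrand in the first term is at least $(1-e^{-\varepsilon T_R})H'(g_k)$. Dividing by $R$ and applying the ergodic theorem to truncations of $H'(g_k)$, we find
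\[
\E H'(g_k(0))\int_{-1}^1\big(1-e^{-\varepsilon(1-|y|)}\big)dy\le\frac{\varepsilon k}{t}.
\]
Now let $\varepsilon\to0$, and use (\ref{H}) for the second claim.
\end{proof}

\section{Comparison of two stationary ensembles}

In this section we prove that the top curves of any two ergodic Gibbs ensembles are stochastically ordered, and deduce the uniqueness part of Theorem~\ref{main}.

A \emph{test function} is a non-decreasing map $F:\R^q\to[0,1]$ which is $1$-Lipschitz for the $\ell^1$ norm, together with dyadic points $x_1,\ldots,x_q\ge0$. We write
\[
F_x(L)=F\big(h_1(x+x_1),\ldots,h_1(x+x_q)\big).
\]

\begin{prop}\label{compare}
Let $L$ and $L^*$ be independent ergodic Gibbs ensembles, with tail $\sigma$-fields $\T$ and $\T^*$. Suppose that $\kappa=\E G_0(L^*)-\E G_0(L)>0$ for some test function $G$. Then, for every test function $F$,
\[
\E[F_0(L)\mid\T]\le\E[F_0(L^*)\mid\T^*]\qquad\text{almost surely.}
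\]
\end{prop}

Fix $F$, with $q$ arguments, and an integer $r$ exceeding all the points attached to $F$ and $G$. We will use integers $n\ge12$ and $w>r$, a multiple $R$ of $w$, and a small dyadic mesh $\delta$. Until the end of section 3.3, we condition on the $\sigma$-fields $\F=\F_{n,[0,R]}$ of $L$ and $\F^*$ of $L^*$, so that all boundary values are deterministic.

\subsection{Sign clusters}

The \emph{sites} are the pairs $z=(k,x)$ with $1\le k\le n+1$ and $x\in\delta\Z\cap[0,R]$. We call $k$ the \emph{level}, and level $1$ the \emph{top}. The boundary consists of level $n+1$ and the two \emph{sides} $x=0$ and $x=R$. The remaining sites are interior. Edges join nearest neighbours, at least one of which is interior.

In the Gibbs weight, replace each integral by its Riemann sum over the interior sites. The values of $L$ at the interior sites then have density proportional to $\exp(-\sum_eV_e(L))$, where
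\[
V_e(L)=\frac{(L_k(x+\delta)-L_k(x))^2}{2\delta}\qquad\text{or}\qquad V_e(L)=\delta H(L_{k+1}(x)-L_k(x))
\]
according as $e$ is horizontal or vertical. We do the same for $L^*$, independently, and set $\varphi=L-L^*$. Until the end of section 3.3, $\P$ and $\E$ refer to this discrete model.

The following construction is Sheffield's~\cite[Chapter 8]{sh}. To \emph{swap} at a site is to exchange the values of $L$ and $L^*$ there. For an edge $e=\{z,z'\}$, let $A_e=V_e(L)+V_e(L^*)$, and let $B_e$ be the same quantity after swapping at one end of $e$. By strict convexity, $B_e>A_e$ if and only if $\varphi(z)\varphi(z')>0$. Given $(L,L^*)$, declare the edges open independently with probabilities $(1-e^{A_e-B_e})^+$. The joint density of the fields and the edge states is proportional to
\begin{equation}\label{joint}
\prod_{e\text{ open}}\big(e^{-A_e}-e^{-B_e}\big)^+\prod_{e\text{ closed}}e^{-\max(A_e,B_e)} .
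\end{equation}

The sign of $\varphi$ is constant on each open cluster. Let $\cP$ and $\cN$ be the unions of the clusters that contain a boundary site with $\varphi>0$ and $\varphi<0$ respectively. Interior sites outside $\cP\cup\cN$ are called \emph{free}. Let $(\tilde L,\tilde L^*)$ be obtained by swapping at every free site. Swapping at both ends of an edge preserves $A_e$ and $B_e$, while swapping at one end exchanges them. Hence this operation preserves (\ref{joint}). It also preserves $\cP$, $\cN$ and the values of the fields on these sets.

Let $\G$ be generated by $\cN$ and the values of $(L,L^*)$ on $\cN$. By a \emph{component} we mean a connected component of the set of interior sites outside $\cN$. The event that $\cN$ equals a given set depends only on the edges inside that set and on the edges leaving it being closed. Summing (\ref{joint}) over the states of the other edges gives the following description. Given $\G$, the restrictions of $(L,L^*)$ to the components are independent, and the restriction to a component $D$ has density proportional to $e^{-\Psi}$, where
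\begin{equation}\label{Psi}
\Psi=\sum_{e\text{ meets }D\text{ but not }\cN}A_e+\sum_{e\text{ joins }D\text{ to }\cN}\max(A_e,B_e).
\end{equation}
This is a convex function on $(\R^2)^D$.

Write $D_k$ for the set of sites of $D$ at level $k$, and $|D_k|$ for $\delta$ times their number. Let $U_k(D)$ be the sum of $A_e$ over the vertical edges between $D_k$ and $D_{k+1}$. Set
\[
W=n^{1/4},\qquad M=n^{5/4}.
\]
A level $k\le n-1$ is \emph{light} for $D$ if $|D_k|\le W$ and $\E[U_k(D)\mid\G]\le M$. Otherwise it is \emph{heavy}. The component $D$ is \emph{good} if it is not adjacent to either side, if $|D_1|\le W$, and if fewer than $n/4$ of the levels $1,\ldots,n-1$ are heavy. Otherwise it is \emph{bad}. These notions are $\G$-measurable.

\subsection{Good components}

We use the coupling of Funaki and Spohn~\cite{fs} in the following form.

\begin{lem}\label{coupling}
Let $\Psi$ and $\check\Psi$ be smooth, uniformly convex functions on $\R^N$ whose gradients grow at most exponentially. There is a pair $(X,\check X)$, with marginal densities proportional to $e^{-\Psi}$ and $e^{-\check\Psi}$, such that for each $i$,
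\[
\E\big[(X_i-\check X_i)\big(\partial_i\Psi(X)-\partial_i\check\Psi(\check X)\big)\big]=0 .
\]
\end{lem}

\begin{proof}
Solve $dX=-\nabla\Psi(X)ds+\sqrt2\,d\beta$ and $d\check X=-\nabla\check\Psi(\check X)ds+\sqrt2\,d\beta$ with the same Brownian motion $\beta$, starting each process from its invariant law. The expression in brackets equals $-\frac12\frac d{ds}(X_i-\check X_i)^2$. At a uniform random time in $[0,T]$, its mean is therefore $O(1/T)$. The marginals do not depend on $T$ and have Gaussian tails, so any weak limit point as $T\to\infty$ has the required property.
\end{proof}

The next estimate says that the top of a good component does not distinguish between the two ensembles.

\begin{lem}\label{narrow}
There are numbers $\varepsilon_n\to0$, depending only on $n$, such that $|\E[\varphi(z)\mid\G]|\le\varepsilon_n$ for every top site $z$ of a good component.
\end{lem}

\begin{proof}
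We work conditionally on $\G$, with a good component $D$. In (\ref{Psi}), replace $\max(A_e,B_e)$ by $\epsilon\log(e^{A_e/\epsilon}+e^{B_e/\epsilon})$, which is smooth, convex and symmetric in $A_e$ and $B_e$. It suffices to prove the bound for all small $\epsilon$. For such $\epsilon$, we have $\E U_k(D)\le2M$ at every light level.

Let $\check\Psi$ be $\Psi$ composed with the swap at all sites of $D$. Since $D$ is not adjacent to the sides, $\Psi$ and $\check\Psi$ differ only in the terms for edges between levels $n$ and $n+1$. For the same reason, each horizontal run of sites of $D$ has a site of $\cN$ at both ends. For a horizontal edge from $z\in D$ to $\cN$, both $A_e$ and $B_e$ equal $|X(z)|^2/2\delta$ plus an affine function of $X(z)\in\R^2$. The corresponding term of $\Psi$ is therefore $|X(z)|^2/2\delta$ plus a convex function. In particular $\Psi$ and $\check\Psi$ are uniformly convex.

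Take $(X,\check X)$ as in Lemma~\ref{coupling}, and set $\Delta=X-\check X$ on $D$ and $\Delta=0$ elsewhere. The first coordinate of $\Delta(z)$ has mean $\E\varphi(z)$. Define
\[
b_k=\frac1\delta\sum_x|\Delta(k,x+\delta)-\Delta(k,x)|^2,
\]
\[
v_k=\delta\sum\big(H'(g)-H'(\check g)\big)(g-\check g),\qquad Z_k=\delta\sum\big|H'(g)-H'(\check g)\big| .
\]
The last two sums run over the vertical edges between $D_k$ and $D_{k+1}$ and over both coordinates, and $g,\check g$ are the corresponding gaps of $X,\check X$. By the Cauchy--Schwarz inequality along a horizontal run,
\begin{equation}\label{poincare}
\max_{D_k}|\Delta|^2\le|D_k|\,b_k .
\end{equation}

Fix $k\le n-1$ and add up the identities of Lemma~\ref{coupling} over all coordinates at levels $1,\ldots,k$. The terms before taking expectations are as follows.
\begin{itemize}
\item The horizontal edges at level $j\le k$ contribute at least $b_j$.
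\item The vertical edges from $D$ to $\cN$ contribute a non-negative amount, by convexity.
\item The edges between $D_j$ and $D_{j+1}$ contribute $v_j$ if $j<k$.
\item The edges between $D_k$ and $D_{k+1}$ contribute at least $-Z_k\max_{D_k}|\Delta|$.
\end{itemize}
Set $S_k=\sum_{j<k}\E(b_j+v_j)$. Using (\ref{poincare}), we obtain at every light level
\begin{equation}\label{energy}
S_k+\E b_k\le\big(W\,\E b_k\big)^{1/2}\big(\E Z_k^2\big)^{1/2}.
\end{equation}

We now bound $Z_k$. Write $U$ for $U_k(D)$ evaluated at $X$, and $Y$ for the sum of its values at $X$ and $\check X$. These two values have the same law. By (\ref{H}), both $|H'(g)-H'(\check g)|$ and the difference quotient of $H'$ between $g$ and $\check g$ are at most $H(g)+H(\check g)$. Hence
\begin{equation}\label{Z}
Z_k\le Y,\qquad Z_k^2\le Yv_k .
\end{equation}
The function $(s,X)\mapsto\Psi-U+e^sU$ is convex, because $U$ is a sum of exponentials of affine functions. By Pr\'ekopa's theorem~\cite{pre}, $s\mapsto\log\E\exp((1-e^s)U)$ is concave. It vanishes at $s=0$ and has derivative $-\E U$ there. Taking $s=-\log2$ gives $\E e^{U/2}\le2^{\E U}$. So $\E e^{Y/4}\le4^M$ at a light level. As $y^2e^{-y/4}$ decreases for $y\ge8$,
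\[
\E[Y^2;\,Y>8M]\le64M^2e^{-2M}4^M\le\tau^2,\qquad\text{where }\tau=8Me^{-M/4}.
\]
Together with (\ref{Z}), this yields
\[
\E Z_k^2\le128M^2,\qquad\E Z_k^2\le8M\,\E v_k+\tau^2 .
\]

Insert each of these bounds in (\ref{energy}) and use the inequality between arithmetic and geometric means. At every light level,
\[
S_k\le32WM^2,\qquad S_k-\tfrac14W\tau^2\le\sqrt{2WM}\,(S_{k+1}-S_k).
\]
The sequence $S_k-\frac14W\tau^2$ is non-decreasing. If it is positive at $k=2$, it is multiplied by at least $1+(2WM)^{-1/2}$ at each light level $k\ge2$. There are at least $n/2+1$ such levels, and at the last of them we can use the first inequality. Therefore
\[
S_2\le\tfrac14W\tau^2+32WM^2\Big(1+\frac{n^{-3/4}}{\sqrt2}\Big)^{-n/2}.
\]
The right-hand side is $O(e^{-cn^{1/4}})$ for some $c>0$. Finally, (\ref{poincare}) gives $|\E\varphi(z)|\le(W\,\E b_1)^{1/2}\le(WS_2)^{1/2}$ for $z\in D_1$.
\end{proof}

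\subsection{An inequality in finite volume}

We first count the bad components. Let $U_{\rm tot}$ be the sum of $A_e$ over all vertical edges between levels $k$ and $k+1$, for $k\le n-1$. At most $2n$ components are adjacent to the sides. Since $\sum_D|D_k|\le R$ for each $k$, at most $R/W$ components have $|D_1|>W$. The number with at least $n/4$ heavy levels is at most
\[
\frac4n\sum_D\sum_{k=1}^{n-1}\Big(\frac{|D_k|}W+\frac{\E[U_k(D)\mid\G]}M\Big)\le\frac{4R}W+\frac{4\,\E[U_{\rm tot}\mid\G]}{nM}.
\]
The number $N_{\rm bad}$ of bad components thus satisfies
\begin{equation}\label{bad}
\E N_{\rm bad}\le2n+5Rn^{-1/4}+4n^{-9/4}\,\E U_{\rm tot}.
\end{equation}

Next we use $G$ to show that $\cN$ reaches the top often. Divide $[0,R)$ into the windows $J_i=[iw,(i+1)w)$. Let $E_i$ be the event that no interior top site in $J_i$ belongs to $\cN$, and set
\[
Y_i=\frac\delta w\sum_{iw<x<(i+1)w-r}\big(G_x(L^*)-G_x(L)\big).
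\]
On $E_i$, each interior top site of $J_i$ is free or lies in $\cP$. In either case $\tilde L^*\le L$ and $\tilde L\ge L^*$ at that site. So on $E_i$, the value of $Y_i$ after swapping is at most $-Y_i$. The swap preserves the law and the event $E_i$, whence $\E[Y_i;E_i]\le0$ and
\begin{equation}\label{window}
\P(E_i)\le\kappa^{-1}\,\E|Y_i-\kappa| .
\end{equation}

A top site of $\cN$ is joined to the boundary by a path in $\cN$. By planarity, no component contains top sites on both sides of it. Hence $D_1$ meets at most two windows for which $E_i$ fails, and
\begin{equation}\label{planar}
\sum_{D\text{ bad}}|D_1|\le2wN_{\rm bad}+w\sum_i\mathbf 1_{E_i}.
\end{equation}

We can now estimate the effect of $\cP$ on $F$. The difference $L-\tilde L^*$ vanishes at free sites and equals $\varphi$ at the other interior sites. For $0<x<R-r$, it follows that
\[
\E F_x(L)-\E F_x(L^*)=\E\big[F_x(L)-F_x(\tilde L^*)\big]\le\sum_{l=1}^q\E\big[\big((1\wedge\varphi)\mathbf 1_\cP\big)(1,x+x_l)\big].
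\]
In bad components we bound $1\wedge\varphi$ by $1$. For the others, note that the swap changes the sign of $\varphi$ at free sites and preserves $\G$. So, for an interior site $z$, we have $\E[\varphi(z)\mathbf 1_\cP(z)\mid\G]=\E[\varphi(z)\mid\G]$ on the event $z\notin\cN$. By Lemma~\ref{narrow}, this is at most $\varepsilon_n$ at the top sites of good components. Summing over $x$ and using (\ref{bad}), (\ref{window}) and (\ref{planar}), we arrive at
\begin{multline}\label{finite}
\frac\delta q\sum_{0<x<R-r}\big(\E F_x(L)-\E F_x(L^*)\big)^+\\
\le R\varepsilon_n+2w\big(2n+5Rn^{-1/4}+4n^{-9/4}\,\E U_{\rm tot}\big)+\frac w\kappa\sum_i\E|Y_i-\kappa| .
\end{multline}

\subsection{Proof of the comparison, and uniqueness}

\begin{proof}[Proof of Proposition~\ref{compare}]
Let $\delta\to0$ in (\ref{finite}) with the boundary values fixed. The Riemann sum weights are bounded by one and converge pointwise. So the weighted bridge laws converge in total variation to the conditional laws of $L$ and $L^*$. The mean of $U_{\rm tot}$ also converges, because $U_{\rm tot}$ times the weight is bounded. Now average over the boundary values. From here on, $\E$ refers to the original ensembles.

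By Lemma~\ref{force}, the limit of $\E U_{\rm tot}$ has mean at most $Rn^2/(\alpha t)$. By stationarity, each of the terms $\E|Y_i-\kappa|$ becomes
\[
\eta(w)=\E\Big|\frac1w\int_0^{w-r}\big(G_x(L^*)-G_x(L)\big)dx-\kappa\Big| .
\]
The ergodic theorem, applied to $L$ and $L^*$ separately, shows that $\eta(w)\to0$ as $w\to\infty$. The left-hand side of (\ref{finite}) becomes
\[
\frac1q\int_0^{R-r}\E\big(\E[F_x(L)\mid\F]-\E[F_x(L^*)\mid\F^*]\big)^+dx .
\]
By Jensen's inequality, this does not increase when $\F,\F^*$ are replaced by $\T,\T^*$. The tail $\sigma$-fields are preserved by $\theta_x$, so the integrand then no longer depends on $x$. Dividing by $R$ and letting $R\to\infty$, we get
\[
\frac1q\,\E\big(\E[F_0(L)\mid\T]-\E[F_0(L^*)\mid\T^*]\big)^+\le\varepsilon_n+2w\Big(5+\frac4{\alpha t}\Big)n^{-1/4}+\frac{\eta(w)}\kappa .
\]
Let $n\to\infty$ and then $w\to\infty$.
\end{proof}

\begin{cor}\label{unique}
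\begin{enumerate}
\item Any two ergodic Gibbs ensembles have the same law, up to a deterministic additive constant.
\item Every ergodic Gibbs ensemble is extremal.
\item If $L$ is a Gibbs ensemble for which $h_1$ is stationary, then $L$ has the law of $L^\circ+c$, where $L^\circ$ is an ergodic Gibbs ensemble and $c$ is independent of $L^\circ$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Write $L\preceq L^*$ if $\E F_0(L)\le\E F_0(L^*)$ for all test functions $F$. By Proposition~\ref{compare}, if $L^*\preceq L$ fails then $L\preceq L^*$. Hence the closed sets $\{c:L\preceq L^*+c\}$ and $\{c:L^*+c\preceq L\}$ cover $\R$. Letting $c\to\mp\infty$ shows that neither is the whole of $\R$, so they have a common point $c$. Test functions determine the law of a stationary process. So the top curves of $L$ and $L^*+c$ have the same law, and Lemma~\ref{top} applies.

(2) Let $L^*$ be an independent copy of $L$ and let $c>0$. The pair $(L,L^*+c)$ satisfies the hypothesis of Proposition~\ref{compare}, with $G$ strictly increasing. Letting $c\downarrow0$, we find that $\E[F_0(L)\mid\T]\le\E[F_0(L^*)\mid\T^*]$ almost surely. The two sides are independent and identically distributed, and hence constant. By stationarity the same is true of $\E[F_x(L)\mid\T]$ for every $x$. Thus conditioning on a tail event of positive probability does not change the law of the top curve. By Lemma~\ref{top} it does not change the law of $L$, so the event has probability one.

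(3) By Lemma~\ref{top}, $L$ is stationary. Limits of ergodic averages of local functions are $\T$-measurable, so every invariant event agrees almost surely with a tail event. The ergodic components of $L$ are therefore Gibbs ensembles. By (1), they are the laws of $L^\circ+c$ for a single $L^\circ$. The constant $c$ is a measurable function of the component, since it can be read off from the mean of $\arctan L_1(0)$.
\end{proof}

\section{Ground states of the Toda chain in a constant field}

In this section we construct an ergodic Gibbs ensemble from finite systems. With the convention $y_{n+1}=0$, consider the Schr\"odinger operator on $\R^n$
\[
\mathcal H_n=-\frac12\Delta+V_n,\qquad V_n(y)=\sum_{k=1}^nH(y_{k+1}-y_k)+\frac1t\sum_{k=1}^ny_k .
\]
For $H(g)=e^g$, this is the open quantum Toda chain resting on a wall in a constant field. In terms of the gaps, $V_n=\sum_k(H(g_k)-kg_k/t)$, which tends to infinity with $|y|$. So $\mathcal H_n$ has discrete spectrum and a positive normalised ground state $\Omega_n$. Let $(X^n(x),\ x\in\R)$ be the stationary diffusion with generator
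\[
\frac12\Delta+\nabla\log\Omega_n\cdot\nabla ,
\]
and put $X^n_k=0$ for $k>n$. Define $\gamma_k$ by $H'(\gamma_k)=k/t$.

\begin{thm}\label{ground}
As $n\to\infty$, the ensemble $(X^n_k(x)-\E X_1^n(0)-x^2/2t)$ converges in law to an ergodic Gibbs ensemble $\Lambda$. There are positive constants $C$ and $c$, depending only on $H$ and $t$, such that for all $k\ge1$ and $s\ge0$,
\begin{align}
\P\big(|\Lambda_{k+1}(0)-\Lambda_k(0)-\gamma_k|>sk^{-1/4}\big)&\le Ce^{-cs},\label{gap}\\
\Var\Lambda_k(0)&\le Ck^{-1/2}\log(k+1).\label{var}
\end{align}
\end{thm}

We write $X=X^n$ and $g_k=X_{k+1}-X_k$. Constants do not depend on $k$ or $n$. The following lemma is an application of the Brascamp--Lieb inequality; for related uses of log-concavity in line ensembles, see Wu~\cite{wu}.

\begin{lem}\label{bl}
Linear functionals of $X$ have log-concave laws. Let $\phi_k$ and $\psi_k$ be compactly supported functions of bounded variation, and let $F_k$ be $C^1$ functions with compactly supported derivatives. Then, with sums over $k\le n$,
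\begin{align}
\Var\sum_k\int\phi_k\,dX_k&\le\sum_k\int\phi_k^2\,dx,\label{bl1}\\
\Var\sum_k\int\psi_kF_k(g_k)\,dx&\le\sum_k\E\int\psi_k^2\,\frac{F_k'(g_k)^2}{H''(g_k)}\,dx .\label{bl2}
\end{align}
\end{lem}

\begin{proof}
By the Feynman--Kac formula, $X$ is the limit in law, as $T\to\infty$, of Brownian bridges on $[-T,T]$ from $0$ to $0$ weighted by $\exp(-\int V_n)$. These are in turn limits of discrete models as in section 3.1. The energy of the discrete model is convex, and its Hessian in the direction $u$ is
\[
\sum_{k,x}\frac{(u_k(x+\delta)-u_k(x))^2}\delta+\sum_{k,x}\delta H''(g_k(x))\big(u_{k+1}(x)-u_k(x)\big)^2 .
\]
The Brascamp--Lieb inequality~\cite{brl} bounds the variance of a function $f$ by the mean of $\sup_u(df\cdot u)^2/\mathrm{Hess}(u,u)$. Keeping only the first sum, or only the second, gives the discrete forms of (\ref{bl1}) and (\ref{bl2}). Variances are lower semicontinuous under weak convergence, and $F_k'^2/H''$ is bounded and continuous, so both inequalities pass to the limit. Log-concavity is also preserved by linear maps and weak limits~\cite{bor}.
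\end{proof}

\begin{proof}[Proof of Theorem~\ref{ground}]
\emph{The gaps.} Let $k\le n$. The ground state minimises the energy among its translates in the direction $e_1+\cdots+e_k$. Differentiating gives $\E H'(g_k)=k/t$. Set $w=32tk^{-1/2}$ and $A=w^{-1}\int_0^wH'(g_k)dx$. Apply (\ref{bl2}) to functions $F_k$ increasing to $H'$, with $0\le F_k'\le H''$. Since $H''\le H'$, we obtain $\Var A\le k/(tw)$, and so
\[
\P\big(|tA/k-1|>\tfrac12k^{-1/4}\big)\le\tfrac18 .
\]
We have $A=H'(g_k(x))$ for some $x\in[0,w]$, and $\log H'$ has slope at least $\alpha$. Outside the above event, it follows that $|g_k(x)-\gamma_k|\le k^{-1/4}/\alpha$ for this $x$.

The increments of $X_k$ are centred and log-concave, so (\ref{bl1}) gives
\begin{equation}\label{holder}
\|X_k(x)-X_k(x')\|_4\le C|x-x'|^{1/2}.
\end{equation}
By Kolmogorov's criterion, the oscillation of $g_k$ on $[0,w]$ is at most $C\sqrt w$ with probability at least $7/8$. Hence $\P(|g_k(0)-\gamma_k|>Ck^{-1/4})\le1/4$. As $g_k(0)$ is log-concave, Borell's lemma~\cite{bor} improves this to the bound (\ref{gap}) for $X$.

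\emph{The heights.} We connect $X_k(0)$ to the wall through averages over widening intervals. For $j\ge k$, set
\[
w_j=\sqrt j-\sqrt k+k^{-1/2},\qquad\psi_j=w_j^{-1}\mathbf 1_{[0,w_j]} .
\]
Since $X_{n+1}=0$,
\[
X_k(0)=\Big(X_k(0)-\int\psi_kX_k\,dx\Big)-\sum_{j=k+1}^n\int(\psi_j-\psi_{j-1})X_j\,dx-\sum_{j=k}^n\int\psi_jg_j\,dx .
\]
By (\ref{bl1}), the first term has variance at most $w_k=k^{-1/2}$. The compactly supported primitive of $\psi_j-\psi_{j-1}$ vanishes outside $[0,w_j]$, and its modulus is at most $(w_j-w_{j-1})/w_j\le1/(\sqrt j\,w_j)$. So, by (\ref{bl1}) again, the second term has variance at most $\sum_j1/(jw_j)$.

For the third term, choose $F_j$ equal to the identity on $[\gamma_j-1,\gamma_j+1]$, with $0\le F_j'\le1$ and with $F_j'=0$ outside $[\gamma_j-2,\gamma_j+2]$. Then $F_j'^2/H''\le C/j$ by (\ref{H}). By (\ref{bl2}), the variance of $\sum_j\int\psi_jF_j(g_j)dx$ is at most $C\sum_j1/(jw_j)$. By the gap estimate, $\|g_j(x)-F_j(g_j(x))\|_2\le Ce^{-cj^{1/4}}$, and the sum of these errors over $j\ge k$ is $O(1/k)$. Finally, $w_j\ge(j-k+1)/(2\sqrt j)$, so
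\[
\sum_{j\ge k}\frac1{jw_j}\le\sum_{j\ge k}\frac2{\sqrt j\,(j-k+1)}\le Ck^{-1/2}\log(k+1).
\]
This proves (\ref{var}) for $X$.

\emph{The limit.} These bounds and (\ref{holder}) show that the ensembles in the statement are tight. By the Feynman--Kac and Cameron--Martin formulas, subtracting $x^2/2t$ from every curve removes the linear term of $V_n$. So the $n$th ensemble has the Gibbs property for its first $n$ curves. The Gibbs kernel depends continuously on the boundary values. Hence any limit point $\Lambda$ is a stationary Gibbs ensemble. It satisfies (\ref{gap}) and (\ref{var}), and $\E\Lambda_1(0)=0$ by uniform integrability.

By Corollary~\ref{unique}, $\Lambda$ has the law of $L^\circ+c$ with $c$ independent of the ergodic ensemble $L^\circ$. Then $\Var c\le\Var\Lambda_k(0)$ for every $k$, so $c$ is deterministic by (\ref{var}). Thus $\Lambda$ is ergodic. By Corollary~\ref{unique}, there is only one ergodic Gibbs law with $\E\Lambda_1(0)=0$, so the whole sequence converges.
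\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Lambda$ from Theorem~\ref{ground} and apply Corollary~\ref{unique}.
\end{proof}

\section{The KPZ line ensemble}

Now let $H(g)=e^g$, and set $\mathfrak h(x)=\log Z(t,x)+x^2/2t$, with $Z$ as in the introduction. We use three known facts.
\begin{itemize}
\item There is a Gibbs ensemble $\mathfrak L$, the KPZ line ensemble, whose top curve has the law of $\log Z(t,\cdot)$~\cite[Theorem 2.15]{ch2}.
\item The process $\mathfrak h$ is stationary~\cite{acq}.
\item The process $\mathfrak h$ is ergodic~\cite{cknp}.
\end{itemize}

\begin{thm}\label{kpz}
Let $t>0$.
\begin{enumerate}
\item If $L$ is a Gibbs ensemble for $H(g)=e^g$ and $L_1(x)+x^2/2t$ is stationary, then $L$ has the law of $\mathfrak L+c$, with $c$ independent of $\mathfrak L$.
\item The extremal Gibbs ensembles with this stationarity property are exactly the ensembles $\mathfrak L+c$ with $c\in\R$.
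\item The ensemble $\mathfrak L-\E\mathfrak h(0)$ is the limit of the Toda ground state diffusions in Theorem~\ref{ground}. In particular, $\mathfrak L$ satisfies (\ref{gap}) with $\gamma_k=\log(k/t)$, and (\ref{var}).
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{main}, $\mathfrak L$ has the law of $\Lambda+c$. For an ensemble of this form, the spatial average of $\arctan h_1$ is a strictly increasing function of $c$. Since $\mathfrak h$ is ergodic, $c$ is deterministic, and so equals $\E\mathfrak h(0)$. This gives (1) and (3), and shows that $\mathfrak L$ is extremal. The same spatial average is $\T$-measurable, so an ensemble as in (1) can be extremal only if $c$ is deterministic.
\end{proof}

Part (3) is a positive-temperature counterpart of the convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble~\cite{fsh,ds}, which was proved using determinantal formulas. It exhibits the solution of the KPZ equation, as a process in space, as a limit of coordinates of reversible diffusions. This has the following consequence.

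\begin{cor}
Let $F$ be bounded and continuous, or let $F(y)=y$. Then
\[
x\mapsto\operatorname{Cov}\big(F(\mathfrak h(0)),F(\mathfrak h(x))\big)
\]
is completely monotone on $(0,\infty)$.
\end{cor}

\begin{proof}
Let $f_n(y)=F(y_1-\E X^n_1(0)+\E\mathfrak h(0))$, and let $E_n$ be the lowest eigenvalue of $\mathcal H_n$. For $x\ge0$,
\[
\operatorname{Cov}\big(f_n(X^n(0)),f_n(X^n(x))\big)=\big\langle u_n,e^{-x(\mathcal H_n-E_n)}u_n\big\rangle,\qquad u_n=\big(f_n-\E f_n(X^n(0))\big)\Omega_n .
\]
This is completely monotone by the spectral theorem. By Theorem~\ref{kpz} it converges to the covariance in the statement. When $F(y)=y$, the required uniform integrability follows from (\ref{var}) for $X^n$ and log-concavity. A pointwise limit of completely monotone functions is completely monotone.
\end{proof}

\begin{rem}
At zero temperature, Aggarwal and Huang~\cite{ah} require only that the top curve be asymptotically parabolic. We have not proved the corresponding strengthening of Theorem~\ref{kpz}. Our argument relies on stationarity, both for the bound on the mean force in Lemma~\ref{force} and for the positive density of negative clusters in (\ref{window}).
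\end{rem}

\end{document}
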